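\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\ml}{\mathcal}
\newcommand{\framed}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}#1\end{minipage}}\par\medskip}

\begin{document}

\title{Cohomological stability without transversality or bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Axiom A diffeomorphism or flow without cycles is cohomologically stable in the sense of Katok: its smooth coboundaries form a closed subspace of $\ml{C}^\infty$. No transversality is assumed, and the equation may be twisted by any smooth linear cocycle. As a consequence, the gradient of a Morse function is globally solvable for every Riemannian metric. For diffeomorphisms in this class, we show that the loss of derivatives is bounded exactly when strong transversality holds. The same method gives the stability of locally accessible partially hyperbolic diffeomorphisms, with no bunching condition and no regularity assumption on the invariant bundles.
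\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of class $\ml{C}^\infty$, carrying a smooth diffeomorphism $f$ or a smooth vector field $V$. Given $\phi\in\ml{C}^\infty(M)$, the cohomological equation asks for $u\in\ml{C}^\infty(M)$ such that
$$u\circ f-u=\phi,\qquad\text{or}\qquad Vu=\phi.$$
When a solution exists, $\phi$ is called a coboundary, and every invariant distribution vanishes on it. By the Hahn--Banach Theorem, there is no other obstruction if and only if the coboundaries form a closed subspace of $\ml{C}^\infty(M)$. Following Katok~\cite{Ka01}, the system is then said to be \emph{$\ml{C}^\infty$-stable}; see also~\cite{Fo08}. For vector fields, this property is also known as global solvability. Deciding which systems are stable is one of the basic problems of the subject. A minimal translation of a torus is stable if and only if it is Diophantine, and Avila and Kocsard obtained the same criterion for minimal circle diffeomorphisms~\cite{AvKo11}. Harmonic analysis gives the stability of ergodic toral automorphisms~\cite{Ve86}, of horocycle flows~\cite{FlFo03} and of Diophantine nilflows~\cite{FlFo07}.

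In hyperbolic dynamics, the theory begins with Liv\v{s}ic~\cite{Li72}. He showed that, for a transitive Anosov system, periodic orbits are the only obstruction to the existence of a continuous solution. After the work of Guillemin and Kazhdan on surfaces~\cite{GuKa80}, de la Llave, Marco and Moriy\'on proved that this solution is smooth~\cite{LMM86}, so that these systems are stable; see also~\cite{Jo88}. Katok and Kononenko extended Liv\v{s}ic's result to locally accessible partially hyperbolic diffeomorphisms~\cite{KaKo96}. They obtained $\ml{C}^\infty$-stability only when the stable and unstable bundles are smooth. Wilkinson then proved that continuous solutions are $\ml{C}^r$ for accessible systems which are strongly $r$-bunched~\cite{Wi13}. This gives stability when bunching holds for all $r$, which forces the center Lyapunov exponents to vanish. All these proofs first produce a continuous solution and then show that it is smooth.

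More recently, microlocal analysis gave another approach to this regularity for Anosov flows~\cite{FaSj11, Gu17, GBLe23}. The underlying anisotropic Sobolev spaces have also been constructed on the whole manifold for Morse--Smale flows~\cite{DaRi20}, and for Axiom A flows with strong transversality~\cite{Me21}. Transversality is what guarantees that nonzero covectors annihilating $V$ escape to infinity under the lifted dynamics.

To the best of our knowledge, the stability problem has thus remained open for the two standard extensions of Anosov systems: Smale's Axiom A systems without cycles~\cite{Sm67}, and the partially hyperbolic systems of Katok and Kononenko. In the present article, we solve it in both cases. The strategies above cannot settle the first case, since continuous solutions may fail to be smooth there. Instead, we estimate the jets of a solution which is already known to be smooth, and we propagate these estimates along stable and unstable manifolds.

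\section{Statement of the main results}

\subsection{Dynamical framework}

Let $\ml{E}\rightarrow M$ be a smooth complex vector bundle. We consider two kinds of operators $P$ on $\ml{C}^\infty(M,\ml{E})$.
\begin{itemize}
\item \textbf{Discrete time.} We are given a smooth diffeomorphism $f$ and linear isomorphisms $A(x):\ml{E}_{f(x)}\rightarrow\ml{E}_x$ depending smoothly on $x$. We set $Uu=A\cdot u\circ f$ and $P=U-\mathrm{Id}$.
\item \textbf{Continuous time.} We are given a smooth vector field $V$, with flow $\varphi^t$, and a differential operator $P$ such that $P(gu)=(Vg)u+gPu$ for $g\in\ml{C}^\infty(M)$. We set $f=\varphi^1$ and $U=e^P$. This operator is again of the form $Uu=A\cdot u\circ f$.
\end{itemize}
The equations of the introduction correspond to the trivial line bundle. Other examples are the Lie derivative on forms or tensors, and the linearized conjugacy equation $f^*u-u=\phi$ on vector fields. We write $\|\cdot\|_r$ for the $\ml{C}^r$ norm.

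\begin{defi}
The operator $P$ is \emph{stable with linear loss} if its kernel is finite dimensional, its range is closed in $\ml{C}^\infty(M,\ml{E})$, and there exist an integer $K$ and constants $C_r$ such that every $\phi$ in the range can be written $\phi=Pu$ with
$$\forall r\geq0,\qquad\|u\|_r\leq C_r\|\phi\|_{K(r+1)}.$$
\end{defi}

\subsection{Axiom A systems}

The dynamical notions used below are recalled in appendix~\ref{a:reminder}. Our first result reads as follows.

\framed{
\begin{theo}\label{t:axiomA}
Suppose that the diffeomorphism $f$, or the flow $\varphi^t$, satisfies Axiom A and has no cycles. Then $P$ is stable with linear loss.
\end{theo}}

The vector field is allowed to have zeros. We make no linearization or nonresonance assumption, and stable and unstable manifolds may have tangencies of any order. By theorems of Smale and Palis~\cite{Sm70, Pa87}, the diffeomorphisms in the statement are exactly the smooth ones which are $\Omega$-stable in the $\ml{C}^1$ topology. The Hahn--Banach Theorem immediately gives:

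\begin{coro}
Under the assumptions of Theorem~\ref{t:axiomA}, a smooth section $\phi$ lies in the range of $P$ if and only if it is annihilated by all distributions in the kernel of the transpose ${}^tP$. A distribution lies in the range of ${}^tP$ if and only if it annihilates the finite dimensional kernel of $P$.
\end{coro}

The gradient flow of a Morse function always satisfies Axiom A and has no cycles. Moreover, Morse--Smale vector fields are open and dense on orientable surfaces~\cite{Pe62}, and Axiom A diffeomorphisms without cycles are $\ml{C}^1$-open~\cite{Sm70} and $\ml{C}^0$-dense~\cite{Sh72}. We deduce:

\begin{coro}
The following systems are $\ml{C}^\infty$-stable:
\begin{enumerate}
\item the gradient of any Morse function with respect to any Riemannian metric;
\item an open and dense set of smooth vector fields on each closed orientable surface;
\item a $\ml{C}^1$-open and $\ml{C}^0$-dense set of smooth diffeomorphisms of each closed manifold.
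\end{enumerate}
\end{coro}

\begin{rema}\label{r:example}
Liv\v{s}ic regularity fails in the setting of Theorem~\ref{t:axiomA}. On $(\IR/2\pi\IZ)^2$, take
$$V=\sin y\,\partial_y-2\cos y\sin x\,\partial_x.$$
The nonwandering set consists of a source, a sink and two saddles, and there are no cycles. The function $I=|\tan(x/2)|^{1/2}\sin y$ is a first integral on $\{|x|<\pi\}$. Let $\chi\in\ml{C}_c^\infty(-\pi,\pi)$ be equal to $1$ near $0$. Then $u=\chi(x)I$ is continuous but not $\ml{C}^1$, while $Vu=(V\chi)I$ is smooth. Continuous first integrals on the torus are constant, so this equation has no smooth solution.
\end{rema}

\subsection{Loss of derivatives and transversality}

Transversality is not needed for stability, but it determines the size of the loss.

\framed{
\begin{theo}\label{t:loss}
Let $f$ be an Axiom A diffeomorphism without cycles, and let $Pu=u\circ f-u$. Consider, for integers $r\geq1$ and $s\geq0$, the property
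\begin{equation}\label{e:rs}
\exists C>0,\ \forall u\in\ml{C}^\infty(M),\qquad\|u\|_r\leq C\left(\|Pu\|_s+\|u\|_0\right).
\end{equation}
\begin{enumerate}
\item If $f$ satisfies strong transversality, there is $k$ such that~\eqref{e:rs} holds with $s=r+k$ for all $r$.
\item Otherwise, there is $\theta>1$ such that~\eqref{e:rs} fails whenever $s<\theta r$.
\end{enumerate}
\end{theo}}

The first part follows from standard microlocal arguments and from the cotangent description of transversality due to Ma\~n\'e~\cite{Ma77}. The second part shows that, as soon as there is a tangency, the number of derivatives lost in Theorem~\ref{t:axiomA} must grow linearly with $r$. The system is then stable, but it admits no tame estimates.

\subsection{Partially hyperbolic systems}

Let $f$ be partially hyperbolic. We say that $f$ is \emph{locally accessible at $x$} if, for every $\varepsilon>0$, the endpoints of the $su$-paths of length less than $\varepsilon$ starting from $x$ form a neighborhood of $x$.

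\framed{
\begin{theo}\label{t:ph}
Suppose that $f$ is partially hyperbolic and accessible, and that it is locally accessible at every point of some nonempty open set. Then $P$ is stable with linear loss.
\end{theo}}

The hypothesis of Katok and Kononenko implies local accessibility at every point. Hence Theorem~\ref{t:ph} removes the smoothness of the invariant bundles from their $\ml{C}^\infty$-stability theorem. The center bundle may have any dimension and any Lyapunov exponents. By~\cite{KaKo96}, the theorem applies for instance to all smooth diffeomorphisms in a $\ml{C}^2$ neighborhood of the time-one map of a contact Anosov flow. When such a diffeomorphism has a hyperbolic periodic point, the bunching conditions of~\cite{Wi13} hold only up to a finite order.

Let us also say what we do not prove. We do not know whether cycles can be allowed in Theorem~\ref{t:axiomA}, nor whether accessibility alone is enough in Theorem~\ref{t:ph}. Unlike~\cite{Wi13}, we make no claim on the regularity of solutions which are only assumed to be continuous.

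\subsection{Conventions}

The letter $u$ always denotes a smooth section of $\ml{E}$. Constants $C$ may change from line to line. They may depend on the system and on the orders of differentiation, but never on $u$. We denote by $\IB$ the closed unit ball of a Euclidean space, whose dimension is given by the context.

\section{Jets along stable and unstable manifolds}\label{s:jets}

\subsection{Reduction to an a priori estimate}

We start with a version of Peetre's classical compactness argument.

\begin{lemm}\label{l:peetre}
Suppose that there is an integer $K$ such that
\begin{equation}\label{e:apriori}
\forall r\geq0,\qquad\|u\|_r\leq C_r\left(\|Pu\|_{K(r+1)}+\|u\|_0\right).
\end{equation}
Then $P$ is stable with linear loss.
\end{lemm}

\begin{proof}
On $\operatorname{Ker}P$ we have $\|u\|_1\leq C\|u\|_0$, so this space is finite dimensional by the Arzel\`a--Ascoli Theorem. Let $H\subset\ml{C}^\infty(M,\ml{E})$ be its orthogonal complement for an $L^2$ product. We claim that $\|u\|_0\leq C\|Pu\|_{s_0}$ on $H$ for some $s_0$. Otherwise there are $u_n\in H$ with $\|u_n\|_0=1$ and $\|Pu_n\|_n\leq1/n$. By~\eqref{e:apriori}, this sequence is bounded in $\ml{C}^\infty$. A limit point is then a nonzero element of $H\cap\operatorname{Ker}P$, which is absurd. After increasing $K$, we get $\|u\|_r\leq C_r\|Pu\|_{K(r+1)}$ on $H$. It follows that $P(H)$, which is the range of $P$, is closed.
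\end{proof}

\subsection{The equation satisfied by the jets}

In continuous time, $Uu-u=\int_0^1e^{tP}Pu\,dt$. Hence, in both settings,
\begin{equation}\label{e:U-P}
\|u-U^{\pm1}u\|_r\leq C\|Pu\|_r.
\end{equation}

Embed $M$ in some $\IR^D$, and $\ml{E}$ in a trivial bundle $M\times\IC^{D'}$. Extending $A(x)$ by zero on the orthogonal complement of $\ml{E}_{f(x)}$, we view it as a matrix. Let $\pi$ be a smooth retraction of a compact tubular neighborhood of $M$ onto $M$. We define the \textbf{$r$-jet} of $u$ by
$$j^ru=\left(D^i(u\circ\pi)|_M\right)_{0\leq i\leq r}.$$
It is a smooth map from $M$ to a finite dimensional space $F_r$, and $\sup_M|j^ru|$ is equivalent to $\|u\|_r$. By the chain rule, at every point $z$ of the tubular neighborhood,
\begin{equation}\label{e:jet-of-jet}
\left|D^i\left((j^ru)\circ\pi\right)(z)\right|\leq C\left|j^{r+m}u(\pi(z))\right|\qquad\text{for }0\leq i\leq m.
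\end{equation}

Differentiating the identity $(Uu)\circ\pi=(A\circ\pi)\cdot(u\circ\pi)\circ(f\circ\pi)$, and its analogue for $U^{-1}$, we find smooth maps $A_r^\pm:M\rightarrow\operatorname{End}(F_r)$ such that
$$j^r(U^{\pm1}u)=A_r^\pm\cdot(j^ru)\circ f^{\pm1}.$$
These matrices are block triangular, and the $i$-th diagonal block has norm at most $L_0^{i+1}$, where $L_0\geq1$ does not depend on $i$ or $r$. Endow $F_r$ with the norm $\max_i\eta_r^i|a_i|$. If $\eta_r>0$ is small enough, the off-diagonal part has norm at most $1$. Setting $L=2L_0$ and using~\eqref{e:U-P}, we conclude that $w=j^ru$ satisfies
\begin{equation}\label{e:jet}
\boxed{w=A_r^\pm\cdot w\circ f^{\pm1}+\psi^\pm,\qquad\sup_M\|A_r^\pm\|\leq L^{r+1},\qquad\|\psi^\pm\|_m\leq C\|Pu\|_{r+m}.}
\end{equation}

\subsection{Contracted families of discs}

\begin{defi}\label{d:contracted}
Let $\Lambda$ be a compact $f$-invariant set, let $g$ be $f$ or $f^{-1}$, and let $0<\lambda<1$. A family of smooth maps $\gamma_x:\IB\rightarrow M$, indexed by $x\in\Lambda$ and with $\gamma_x(0)=x$, is \emph{contracted by $g$ at rate $\lambda$} if there are maps $h_x:\IB\rightarrow\IB$ such that
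$$g\circ\gamma_x=\gamma_{g(x)}\circ h_x,\qquad h_x(0)=0,\qquad\|Dh_x\|\leq\lambda,$$
and if the families $(\gamma_x)$ and $(h_x)$ are bounded in $\ml{C}^\infty$.
\end{defi}

The local strong stable manifolds form a family $(\gamma_x^s)$ contracted by $f$. The local strong unstable manifolds form a family $(\gamma_x^u)$ contracted by $f^{-1}$; see appendix~\ref{a:reminder}. Once $\lambda$ is given, we fix an integer $\kappa\geq1$ with $L\lambda^\kappa\leq1/4$, and we set
\begin{equation}\label{e:m}
m(r)=\kappa(r+1),\qquad\text{so that}\qquad L^{r+1}\lambda^{m(r)}\leq\frac14.
\end{equation}

The next lemma is an inequality of Lasota--Yorke type. The fact that high derivatives along contracted leaves beat the growth of any cocycle is classical; see for instance~\cite{dlL92}. We apply it to the full jet of $u$, including the directions transverse to the leaves.

\begin{lemm}\label{l:leaf}
Let $(\gamma_x)_{x\in\Lambda}$ be contracted by $f$ or by $f^{-1}$ at rate $\lambda$. Let $w=j^ru$ and $m\geq m(r)$. Then
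$$\sup_{x\in\Lambda}\|w\circ\gamma_x\|_{\ml{C}^m(\IB)}\leq C\left(\sup_{x\in\Lambda}\|w\circ\gamma_x\|_{\ml{C}^0(\IB)}+\|Pu\|_{r+m}\right).$$
\end{lemm}

\begin{proof}
Set $a_i=\sup_x\sup_{\IB}|D^i(w\circ\gamma_x)|$. These numbers are finite because $u$ is smooth. With the appropriate sign in~\eqref{e:jet}, we have
$$w\circ\gamma_x=(A_r^\pm\circ\gamma_x)\cdot(w\circ\gamma_{g(x)})\circ h_x+\psi^\pm\circ\gamma_x.$$
Differentiate $m$ times. Only one term involves $m$ derivatives of $w\circ\gamma_{g(x)}$, and its norm is at most $L^{r+1}\lambda^ma_m$. Therefore
$$a_m\leq\frac14a_m+C\sum_{i<m}a_i+C\|Pu\|_{r+m}.$$
For $i<m$ and any $\varepsilon>0$, interpolation on $\IB$ gives $a_i\leq\varepsilon a_m+C_\varepsilon a_0$. Taking $\varepsilon$ small, we can absorb $a_m$ in the left-hand side. This bounds $a_m$, and then all the $a_i$.
\end{proof}

\section{Axiom A systems without cycles}

In this section, we prove Theorem~\ref{t:axiomA}. We treat diffeomorphisms and flows together.

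\subsection{Controlled sets}

We say that $Z\subset M$ is \textbf{$K$-controlled} if
$$\forall r\geq0,\qquad\sup_Z|j^ru|\leq C_r\left(\|Pu\|_{K(r+1)}+\|u\|_0\right),$$
and that it is \textbf{controlled} if this holds for some integer $K\geq1$. A finite union of $K$-controlled sets is $K$-controlled. By~\eqref{e:jet}, so is the image of a $K$-controlled set under $f^{\pm1}$. Let $\ml{O}$ be the set of points which have a controlled neighborhood. It is open and $f$-invariant, and each of its compact subsets has a controlled neighborhood. Our main task is the following.

\begin{prop}\label{p:step}
Let $\Lambda$ be a basic set. If $W^u(\Lambda)\setminus\Lambda\subset\ml{O}$, then $W^s(\Lambda)\subset\ml{O}$.
\end{prop}

We fix such a basic set until the end of paragraph~\ref{ss:taylor}. For $0<\varepsilon\leq1$, we set
$$D^u_\varepsilon=\bigcup_{z\in\Lambda}\gamma_z^u(\varepsilon\IB),\qquad D^u=D^u_1.$$
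These are compact subsets of $W^u(\Lambda)$, and $f^{-1}(D^u)\subset D^u$. We will show first that $D^u$ is controlled, and then that a whole neighborhood of $\Lambda$ is.

\subsection{Orbits near a basic set}

We need a finite time version of the asymptotic phase property.

\begin{lemm}\label{l:phase}
There exist $C_1>0$ and $0<\lambda<1$ such that the following holds for all small enough $\delta>0$. Suppose that $x_k=f^k(x_0)$ satisfies $d(x_k,\Lambda)\leq\delta$ for $0\leq k\leq n$. Then there is an orbit segment $y_k=f^k(y_0)$ such that
$$y_k\in D^u\quad\text{and}\quad d(x_k,y_k)\leq C_1\lambda^k\delta\qquad\text{for }0\leq k\leq n.$$
\end{lemm}

\begin{proof}
For $z\in\Lambda$, let $\ml{W}(z)=\gamma_z^u(\IB)$ in discrete time, or when $\Lambda$ is a zero of $V$. Otherwise, let $\ml{W}(z)=\bigcup_{|t|\leq t_0}\varphi^t(\gamma_z^u(\IB))$ with $t_0>0$ small. These are uniformly embedded discs, tangent at $z$ to $E^c\oplus E^u$. By Definition~\ref{d:contracted}, the maps $f^{-i}$, $i\geq0$, are uniformly Lipschitz on them.

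Choose a smooth metric for which $Df$ contracts $E^s$, and for which $E^s$ is so close to $(E^c\oplus E^u)^\perp$ that $Df$ contracts this space too. We claim that there are $\varepsilon>0$, $C_0>0$ and $\lambda<1$ such that, whenever $p\in D^u_\varepsilon$ and $d(x,p)\leq\varepsilon$, one can find $q\in M$ with
\begin{equation}\label{e:projection}
d(f(x),f(q))\leq\lambda\,d(x,p),\qquad d(f^{-i}(p),f^{-i}(q))\leq C_0\,d(x,p)\quad\text{for all }i\geq0.
\end{equation}
Indeed, let $p\in\gamma_z^u(\varepsilon\IB)$ and let $q$ be a point of $\ml{W}(z)$ closest to $x$. For small $\varepsilon$, it is an interior point close to $z$. The minimizing geodesic from $q$ to $x$ has length at most $d(x,p)$ and is orthogonal to $\ml{W}(z)$. Its tangent vectors are thus close to $(E^c\oplus E^u)^\perp(z)$, which gives the first inequality. The second one follows from $d(p,q)\leq2d(x,p)$.

Set $C_1=2+C_0/(1-\lambda)$. Let $\delta\leq\varepsilon$ be so small that any point whose backward orbit stays within $C_1\delta$ of $\Lambda$ belongs to $D^u_\varepsilon$. This is possible by Theorem~\ref{t:facts}(1). We construct by induction points $p_k\in D^u_\varepsilon$, for $0\leq k\leq n$, with $d(x_k,p_k)\leq\lambda^k\delta$.

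Let $p_0$ be a point of $\Lambda$ closest to $x_0$, and set $p_i=f^i(p_0)$ for $i<0$. Given $p_k$ with $k<n$, let $q_k$ be associated with $(x_k,p_k)$ by~\eqref{e:projection}, and set $p_{k+1}=f(q_k)$. Then $d(x_{k+1},p_{k+1})\leq\lambda^{k+1}\delta$. Writing $i_+=\max(i,0)$, we have, for every $i\leq k+1$,
\begin{equation}\label{e:telescope}
d\left(f^{i-k-1}(p_{k+1}),p_i\right)\leq\sum_{j=i_+}^kd\left(f^{i-j}(q_j),f^{i-j}(p_j)\right)\leq\frac{C_0}{1-\lambda}\lambda^{i_+}\delta.
\end{equation}
As $d(p_i,\Lambda)\leq2\delta$, the backward orbit of $p_{k+1}$ stays within $C_1\delta$ of $\Lambda$. Hence $p_{k+1}\in D^u_\varepsilon$, which completes the induction. By~\eqref{e:telescope}, the points $y_k=f^{k-n}(p_n)$ have the required properties.
\end{proof}

We increase $\lambda$ so that it is also a rate for $(\gamma^s_z)$ and $(\gamma^u_z)$, and we define $m(r)$ by~\eqref{e:m}. Fix $\delta$ as in the lemma and set $\ml{U}=\{x:d(x,\Lambda)\leq\delta\}$. We take $\delta$ small enough that $\bigcap_{k\in\IZ}f^k(\ml{U})=\Lambda$, and that the Euclidean segment between two points of $M$ at distance at most $C_1\delta$ lies in the domain of $\pi$. Define the \textbf{exit set}
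$$Z=\Big\{z\in\bigcap_{k\geq0}f^k(\ml{U}):\ f(z)\notin\operatorname{int}\ml{U}\Big\}.$$
It is a compact, possibly empty, subset of $D^u\setminus\Lambda$. Every orbit of $f$ in $W^u(\Lambda)\setminus\Lambda$ meets $Z$, namely just before it first leaves $\operatorname{int}\ml{U}$. By the assumption of Proposition~\ref{p:step}, there are $\eta>0$ and $K_0$ such that the open $2\eta$-neighborhood $Z'$ of $Z$ is $K_0$-controlled.

\subsection{Control on the unstable discs}

We now show that $D^u$ is controlled. There are two cases.

\subsubsection{The case where $\Lambda$ is not an attractor}

For $\rho>0$, set
$$G_\rho=\{y\in D^u:d(y,\Lambda)\geq\rho\}.$$
This compact set is covered by the open sets $f^k(Z')$, $k\in\IZ$, hence by finitely many of them. It is therefore $K_0$-controlled, with $K_0$ independent of $\rho$.

For every $\sigma>0$, there is $\rho>0$ such that $(\gamma_z^u)^{-1}(G_\rho)$ is $\sigma$-dense in $\IB$ for all $z\in\Lambda$. Indeed, otherwise we could find $z_n\in\Lambda$ and $t_n\in\IB$ such that $\gamma_{z_n}^u(\IB\cap B(t_n,\sigma))$ lies within $1/n$ of $\Lambda$. In the limit, an open piece of an unstable disc would lie in $\Lambda$, contradicting Theorem~\ref{t:facts}(2).

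Fix $r$, and set $w=j^ru$ and $a=\sup_{D^u}|w|$. By Lemma~\ref{l:leaf}, the maps $w\circ\gamma_z^u$ have Lipschitz constant at most $C_2(a+\|Pu\|_{r+m(r)})$, where $C_2$ depends on $r$ but not on $u$. Take $\sigma=1/(2C_2)$ and the corresponding $\rho$. We get
$$a\leq\sup_{G_\rho}|w|+\frac12\left(a+\|Pu\|_{r+m(r)}\right).$$
Since $a$ is finite, $D^u$ is $\max(K_0,\kappa+1)$-controlled.

\subsubsection{The case where $\Lambda$ is an attractor}

Here $D^u=\Lambda$. Set
$$N_r=\|Pu\|_{(\kappa+1)(r+1)}+\|u\|_0.$$
We prove by induction on $r$ that $\sup_\Lambda|j^ru|\leq CN_r$. This is clear for $r=0$. Assume that it holds for $r$, fix $x\in\Lambda$, and consider the symmetric multilinear map $\Theta=D^{r+1}(u\circ\pi)(x)$. It is enough to show that $|\Theta|\leq CN_r$. Differentiating $u\circ\pi=(u\circ\pi)\circ\pi$, we see that
$$\Theta=\Theta(D\pi(x)\,\cdot,\ldots,D\pi(x)\,\cdot)+O(|j^ru(x)|).$$
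We may thus restrict $\Theta$ to $T_xM=E^s(x)\oplus E^c(x)\oplus E^u(x)$. We bound it on unit vectors $v_0,\ldots,v_r$, each lying in one of the three summands.
\begin{itemize}
\item \emph{One of the vectors lies in $E^u(x)$.} Apply Lemma~\ref{l:leaf} to $j^ru$ and to the unstable discs. As these discs lie in $\Lambda$, the induction hypothesis gives $|D((j^ru)\circ\gamma_x^u)(0)|\leq CN_r$. This bounds $\Theta(v,\cdot,\ldots,\cdot)$ for unit vectors $v\in E^u(x)$.
\item \emph{One of the vectors lies in $E^c(x)$.} This only occurs for flows, with $E^c=\IR V$ and $V$ nowhere zero on $\Lambda$. The difference $Pu-Vu$ is of order zero in $u$. Differentiating it $r$ times, we find that $\Theta(V(x),\cdot,\ldots,\cdot)$ is bounded on $T_xM$ by $C(\|Pu\|_r+|j^ru(x)|)\leq CN_r$.
\item \emph{All the vectors lie in $E^s(x)$.} Apply Lemma~\ref{l:leaf} to $j^0u=u$ and to the stable discs, with $m=m(r)\geq r+1$. This gives
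$$|D^{r+1}(u\circ\gamma_x^s)(0)|\leq C\left(\|u\|_0+\|Pu\|_{m(r)}\right)\leq CN_r.$$
By the chain rule, this derivative equals the pullback of $\Theta$ by $D\gamma_x^s(0)$, up to $O(|j^ru(x)|)$.
\end{itemize}
The splitting is continuous on $\Lambda$, so $|\Theta|\leq CN_r$ uniformly in $x$. Hence $D^u$ is $(\kappa+1)$-controlled.

\subsection{From the unstable discs to a neighborhood}\label{ss:taylor}

We compare the jet of $u$ along an orbit with its Taylor expansion along the companion orbit of Lemma~\ref{l:phase}. As in Sternberg's treatment of flat remainders~\cite{St58}, the error is summable when the order of the expansion is high enough.

There is an integer $n_0$ with the following property. If $n\geq n_0$, and if an orbit satisfies $x_0,\ldots,x_n\in\ml{U}$ and $x_{n+1}\notin\ml{U}$, then $x_n$ lies within $\eta$ of $Z$. Indeed, any limit of such points $x_n$ with $n\rightarrow\infty$ belongs to $Z$. When $Z$ is empty, this means that there is no such orbit. After increasing $n_0$, we may also assume that $\pi([y_n,x_n])\subset Z'$, where $y_n$ is given by Lemma~\ref{l:phase}. We shall prove that the neighborhood
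$$\ml{U}_0=\bigcap_{k=0}^{n_0}f^{-k}(\ml{U})$$
of $\Lambda$ is controlled.

Fix $r$, and set $m=m(r)$, $w=j^ru$ and
$$B=\sup_{D^u\cup Z'}|j^{r+m}u|+\|Pu\|_{r+m}.$$
For $y\in D^u$, let $T_y$ be the Taylor polynomial of degree $m-1$ of $w\circ\pi$ at $y$. By~\eqref{e:jet-of-jet}, its coefficients are bounded by $CB$.

Let $x_0\in\ml{U}_0$. If its forward orbit leaves $\ml{U}$, let $n\geq n_0$ be the first integer with $x_{n+1}\notin\ml{U}$. Otherwise, let $n$ be arbitrary. Let $y_0,\ldots,y_n$ be given by Lemma~\ref{l:phase}, and set
$$R_k=w(x_k)-T_{y_k}(x_k).$$
For $k<n$, equation~\eqref{e:jet} gives
\begin{equation}\label{e:recursion}
R_k=A_r^+(x_k)R_{k+1}+e_k(x_k),
\end{equation}
where $e_k$ is defined on the tubular neighborhood by
$$e_k=(A_r^+\circ\pi)\cdot T_{y_{k+1}}\circ f\circ\pi+\psi^+\circ\pi-T_{y_k}.$$
The $\ml{C}^m$ norm of $e_k$ is at most $CB$. If both polynomials are replaced by $w\circ\pi$, this expression vanishes identically by~\eqref{e:jet}. Since $f(y_k)=y_{k+1}$, all the derivatives of $e_k$ of order less than $m$ therefore vanish at $y_k$. Taylor's formula gives $|e_k(x_k)|\leq CB\lambda^{km}$. Iterating~\eqref{e:recursion} and using~\eqref{e:m}, we obtain
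\begin{equation}\label{e:final}
|w(x_0)|\leq|T_{y_0}(x_0)|+|R_0|\leq CB+CB\sum_{k=0}^{n-1}4^{-k}+L^{n(r+1)}|R_n|,
\end{equation}
with constants independent of $x_0$ and $n$.

If the orbit leaves $\ml{U}$, then $\pi([y_n,x_n])\subset Z'$. Taylor's formula and~\eqref{e:jet-of-jet} give $|R_n|\leq CB\lambda^{nm}$, so the last term of~\eqref{e:final} is at most $CB$. If the orbit stays in $\ml{U}$, we use instead $|R_n|\leq C\|u\|_{r+m}\lambda^{nm}$. The last term is then at most $C4^{-n}\|u\|_{r+m}$, and we let $n$ tend to infinity. In both cases,
$$\sup_{\ml{U}_0}|j^ru|\leq CB.$$
The set $D^u\cup Z'$ is $K$-controlled for some $K$, and $r+m+1=(\kappa+1)(r+1)$. Hence $\ml{U}_0$ is $K(\kappa+1)$-controlled. Every point of $W^s(\Lambda)$ has an iterate in the interior of $\ml{U}_0$, so $W^s(\Lambda)\subset\ml{O}$. This proves Proposition~\ref{p:step}.

\subsection{Proof of Theorem~\ref{t:axiomA}}

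As there are no cycles, the basic sets can be numbered so that
$$W^u(\Lambda_i)\setminus\Lambda_i\subset\bigcup_{j<i}W^s(\Lambda_j).$$
By Proposition~\ref{p:step} and induction on $i$, each $W^s(\Lambda_i)$ lies in $\ml{O}$. These sets cover $M$. Thus $M$ is controlled, which is the estimate~\eqref{e:apriori}, and Lemma~\ref{l:peetre} concludes the proof.

\begin{rema}
We used the finiteness of high derivatives of $u$ in Lemma~\ref{l:leaf} and when letting $n\rightarrow\infty$ in~\eqref{e:final}. This is why the argument gives an estimate but no regularity statement, in agreement with Remark~\ref{r:example}.
\end{rema}

\section{Loss of derivatives}

In this section, we prove Theorem~\ref{t:loss}. Thus $f$ is an Axiom A diffeomorphism without cycles and $Uu=u\circ f$.

\subsection{Dynamics of covectors}

Let $F(x,\xi)=(f(x),(Df(x)^T)^{-1}\xi)$ be the lift of $f$ to $T^*M$. The pairing $\langle F^n\xi,Df^nv\rangle$ does not depend on $n$. Hence, if $\xi$ does not vanish on $T_xW^s(x)$, then $|F^n\xi|\rightarrow\infty$ as $n\rightarrow+\infty$.

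On the other hand, $x$ lies on the stable manifold of a nonwandering point $z$, and the spaces $Df^n(T_xW^s(x))$ are asymptotic to $E^s(f^n(z))$. The maps induced by $Df^n$ on $T_xM/T_xW^s(x)$ thus expand exponentially. Hence, if $\xi$ vanishes on $T_xW^s(x)$, then $|F^n\xi|$ decays exponentially as $n\rightarrow+\infty$.

The same statements hold for $W^u(x)$ and $n\rightarrow-\infty$. We obtain the following alternative, in the spirit of~\cite{Ma77}. If strong transversality holds, every nonzero covector has an unbounded orbit. If it fails, there are a point $x$, a nonzero $\xi\in T_x^*M$ and $c>0$ such that
\begin{equation}\label{e:decay}
\forall n\in\IZ,\qquad|F^n\xi|\leq Ce^{-c|n|}.
\end{equation}
The point $x$ is wandering, since transversality holds on the nonwandering set.

\subsection{The transverse case}

By compactness of the unit cotangent bundle, there is $N$ such that $\max_{|n|\leq N}|F^n\xi|\geq2|\xi|$ for all $\xi$. Set $\|u\|_{H^s}=\|(1+\Delta)^{s/2}u\|_{L^2}$, where $\Delta$ is the nonnegative Laplacian. The operator
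$$\sum_{|n|\leq N}(U^{-n})^*(1+\Delta)^sU^{-n}$$
is pseudodifferential, with principal symbol
$$\sum_{|n|\leq N}|\det Df^n(x)|\,|F^n\xi|^{2s}\geq c_04^s|\xi|^{2s},$$
where $c_0>0$ does not depend on $s$. When $c_04^s\geq8(2N+1)$, G\aa rding's inequality gives
$$\sum_{|n|\leq N}\|U^nu\|_{H^s}^2\geq4(2N+1)\|u\|_{H^s}^2-C\|u\|_{L^2}^2.$$
We also have $\|U^nu\|_{H^s}^2\leq2\|u\|_{H^s}^2+C\|Pu\|_{H^s}^2$ for $|n|\leq N$. Hence, for all large $s$,
$$\|u\|_{H^s}\leq C\left(\|Pu\|_{H^s}+\|u\|_{L^2}\right).$$
The first part of the theorem follows from the Sobolev embedding.

\subsection{The non-transverse case}

Let $(x,\xi)$ satisfy~\eqref{e:decay}. Fix $\Gamma\geq e^c$ so large that the derivatives of $f^n$ of order $j\geq1$ are $O_j(\Gamma^{j|n|})$. Let $S$ be a smooth real function with $dS(x)=\xi$. Choose coordinates $y$ centered at $x$, and a cutoff function $0\leq\chi\leq1$ equal to $1$ near $0$. For large $\tau$, set
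$$v=\chi(\tau^{1/2}y)e^{i\tau S},\qquad N=\left\lfloor\frac{\log\tau}{8\log\Gamma}\right\rfloor,\qquad u=\sum_{n=-N}^{N-1}v\circ f^n.$$
Since $x$ is wandering, the terms of this sum have disjoint supports. Therefore $\|u\|_0\leq1$ and $\|u\|_r\geq C^{-1}\tau^r$, with $C$ independent of $\tau$.

We have $Pu=v\circ f^N-v\circ f^{-N}$. Set $\mu=\tau e^{-cN}$. As $\Gamma^{4N}\leq\tau^{1/2}$, we have $\mu\geq\tau^{1/2}\Gamma^{3N}$. Let $n=\pm N$. The support of $v\circ f^n$ lies within $C\Gamma^N\tau^{-1/2}$ of $f^{-n}(x)$, and the differential of $S\circ f^n$ at that point is $F^{-n}\xi$. Thus, on this support,
$$\tau|D(S\circ f^n)|\leq C\tau e^{-cN}+C\tau^{1/2}\Gamma^{3N}\leq C\mu.$$
For $j\geq2$, we have
$$\tau|D^j(S\circ f^n)|\leq C\tau\Gamma^{jN}\leq C(\tau^{1/2}\Gamma^N)^j\leq C\mu^j.$$
The derivatives of order $j$ of $\chi(\tau^{1/2}y)\circ f^n$ are also $O((\tau^{1/2}\Gamma^N)^j)$. It follows that
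$$\|Pu\|_s\leq C\mu^s\leq C\tau^{(1-\beta)s},\qquad\text{with}\quad\beta=\frac{c}{8\log\Gamma}\in(0,1).$$
Letting $\tau\rightarrow\infty$, we see that~\eqref{e:rs} forces $r\leq(1-\beta)s$. This proves the second part with $\theta=1/(1-\beta)$.

\section{Partially hyperbolic systems}

We now prove Theorem~\ref{t:ph}. The families $(\gamma_x^s)$ and $(\gamma_x^u)$ are indexed by all of $M$. We let $\lambda$ be a common rate and define $m(r)$ by~\eqref{e:m}. Fix $r$ and set $m=m(r)$. By Lemma~\ref{l:peetre}, it is enough to prove that
$$\|u\|_r\leq C\left(\|Pu\|_{r+m}+\|u\|_0\right).$$
Suppose that this fails. Then there are smooth sections $u_n$, with jets $w_n=j^ru_n$, such that
\begin{equation}\label{e:bad}
\sup_M|w_n|=1,\qquad\|Pu_n\|_{r+m}+\|u_n\|_0\longrightarrow0.
\end{equation}
By Lemma~\ref{l:leaf}, there is a constant $C_3$ such that
\begin{equation}\label{e:leafbound}
\forall n,\ \forall x\in M,\qquad\|w_n\circ\gamma_x^s\|_{\ml{C}^m(\IB)}+\|w_n\circ\gamma_x^u\|_{\ml{C}^m(\IB)}\leq C_3.
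\end{equation}
Let $\ml{Z}$ be the largest open set on which $w_n\rightarrow0$ locally uniformly. It is $f$-invariant by~\eqref{e:jet}.

\subsection{Compactness from local accessibility}

By~\eqref{e:leafbound}, the maps $w_n$ are uniformly Lipschitz along $su$-paths. They are therefore equicontinuous at every point where $f$ is locally accessible. By assumption, this holds on a nonempty open set, and the sequence $(w_n)$ is relatively compact there for locally uniform convergence. Moreover, $w_n\rightarrow0$ in the sense of distributions, because $u_n\rightarrow0$ uniformly. The only possible limit is thus zero, and $\ml{Z}$ is not empty.

\subsection{Unique continuation along the leaves}

Without bunching, the cocycle $A_r^+$ need not have holonomies along the leaves. The following lemma replaces them.

\begin{lemm}\label{l:continuation}
The set $\ml{Z}$ is a union of strong stable leaves, and also a union of strong unstable leaves.
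\end{lemm}

\begin{proof}
We treat stable leaves; the other case follows by using $f^{-1}$. The union $\ml{Z}'$ of the stable leaves meeting $\ml{Z}$ is open. It is enough to show that $w_n(y_n)\rightarrow0$ for every sequence $y_n$ converging to a point $y\in\ml{Z}'$, since this implies locally uniform convergence on $\ml{Z}'$.

Let $x\in\ml{Z}$ be on the leaf of $y$. By~\eqref{e:jet}, we may replace $x$, $y$ and $y_n$ by a fixed forward iterate. We can thus assume that $y$ is very close to $x$ in its leaf. By continuity of the foliation, there are then points $x_n\rightarrow x$ with $y_n\in\gamma_{x_n}^s(\IB)$ for large $n$.

Fix $k\geq0$ and set $v_n=w_n\circ\gamma^s_{f^k(x_n)}$. As $f^k(x)\in\ml{Z}$, the maps $v_n$ tend to zero uniformly on a fixed neighborhood of $0$. They are bounded in $\ml{C}^m$, so by interpolation their derivatives of order less than $m$ tend to zero at $0$. Taylor's formula and~\eqref{e:leafbound} give, uniformly for $t\in\IB$,
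$$|v_n(t)|\leq C_3|t|^m+o(1).$$
Now $f^k(y_n)\in\gamma^s_{f^k(x_n)}(\lambda^k\IB)$. Iterating~\eqref{e:jet} $k$ times and using~\eqref{e:m}, we get
$$\limsup_{n\rightarrow\infty}|w_n(y_n)|\leq L^{k(r+1)}\limsup_{n\rightarrow\infty}|w_n(f^k(y_n))|\leq C_3\left(L^{r+1}\lambda^m\right)^k\leq C_34^{-k}.$$
The constant $C_3$ does not depend on $k$, so $w_n(y_n)\rightarrow0$.
\end{proof}

\subsection{Conclusion}

By Lemma~\ref{l:continuation} and accessibility, the nonempty set $\ml{Z}$ is all of $M$. Hence $w_n\rightarrow0$ uniformly. This contradicts~\eqref{e:bad} and proves Theorem~\ref{t:ph}.

\appendix

\section{Background on hyperbolic and partially hyperbolic dynamics}\label{a:reminder}

We gather here the classical definitions and results used in the text.

\subsection{Invariant manifolds}

A compact $f$-invariant set $\Lambda$ is \textbf{partially hyperbolic} if it carries a continuous invariant splitting $T_\Lambda M=E^s\oplus E^c\oplus E^u$ with the following property. For some metric, all unit vectors $v^\sigma\in E^\sigma(x)$, $x\in\Lambda$, satisfy
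$$|Dfv^s|<1<|Dfv^u|\qquad\text{and}\qquad|Dfv^s|<|Dfv^c|<|Dfv^u|.$$
By the stable manifold theorem~\cite{HPS77}, each $x\in\Lambda$ has a local strong stable manifold. In exponential coordinates, it is the graph of a smooth map over a ball of small fixed radius in $E^s(x)$, and it is tangent to $E^s(x)$ at $x$. These graphs are bounded in $\ml{C}^\infty$ and depend continuously on $x$.

Identify this ball with $\IB$ by a linear similarity, which need not depend continuously on $x$. We get uniformly bi-Lipschitz parametrizations $\gamma_x^s$. If the radius is small enough, they are contracted by $f$ in the sense of Definition~\ref{d:contracted}. The same construction for $f^{-1}$ gives $\gamma_x^u$.

The diffeomorphism $f$ is partially hyperbolic if $M$ is a partially hyperbolic set with $E^s$ and $E^u$ nonzero. The discs above are then plaques of two continuous foliations with smooth leaves. An \textbf{$su$-path} is a finite concatenation of $\ml{C}^1$ arcs, each contained in a leaf of one of these foliations. We say that $f$ is \textbf{accessible} if any two points are joined by such a path.

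\subsection{Axiom A systems}

A diffeomorphism satisfies \textbf{Axiom A} if its nonwandering set is hyperbolic and is the closure of the periodic points~\cite{Sm67}. For a flow, one asks that the nonwandering set be the disjoint union of finitely many hyperbolic zeros and of a hyperbolic set in which closed orbits are dense.

The nonwandering set then splits into finitely many \textbf{basic sets} $\Lambda_i$, which are compact, invariant, transitive and locally maximal. Each of them is partially hyperbolic for $f$. One has $E^c=\IR V$ for the nonsingular basic sets of a flow, and $E^c=0$ in the other cases. Let $W^s(\Lambda_i)$ and $W^u(\Lambda_i)$ be the sets of points whose forward, respectively backward, orbit tends to $\Lambda_i$. Each of these two families is a partition of $M$.

The system has \textbf{no cycles} if the basic sets can be numbered so that $W^u(\Lambda_i)\setminus\Lambda_i\subset\bigcup_{j<i}W^s(\Lambda_j)$. For an Axiom A diffeomorphism, every $x\in M$ lies on the stable manifold $W^s(x)$ of a nonwandering point and on the unstable manifold $W^u(x)$ of a nonwandering point. \textbf{Strong transversality} means that $T_xW^s(x)+T_xW^u(x)=T_xM$ for all $x$.

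\begin{theo}\label{t:facts}
Let $\Lambda$ be a basic set of a diffeomorphism or of a flow.
\begin{enumerate}
\item For every $0<\varepsilon\leq1$, there is a neighborhood $\ml{V}$ of $\Lambda$ such that
$$\bigcap_{k\geq0}f^k(\ml{V})\subset\bigcup_{z\in\Lambda}\gamma_z^u(\varepsilon\IB).$$
\item Suppose that $\Lambda$ contains a nonempty open subset of one of the discs $\gamma_z^u(\IB)$. Then $\Lambda$ is an \textbf{attractor}, that is, $W^u(\Lambda)=\Lambda$.
\end{enumerate}
\end{theo}

The first statement is the in-phase theorem~\cite{HPPS70}; see also~\cite[Ch.~3]{Bo75} and, for flows,~\cite{FiHa19}. The second one is proved in~\cite[Ch.~4]{Bo75} for diffeomorphisms and in~\cite[Sect.~5]{BoRu75} for flows.

\begin{thebibliography}{99}
\bibitem{AvKo11} A.~Avila, A.~Kocsard, \emph{Cohomological equations and invariant distributions for minimal circle diffeomorphisms}, Duke Math. J. 158 (2011), 501--536
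\bibitem{Bo75} R.~Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer (1975)
\bibitem{BoRu75} R.~Bowen, D.~Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975), 181--202
\bibitem{DaRi20} N.V.~Dang, G.~Rivi\`ere, \emph{Spectral analysis of Morse--Smale flows I: construction of the anisotropic spaces}, J. Inst. Math. Jussieu 19 (2020), 1409--1465
\bibitem{FaSj11} F.~Faure, J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. 308 (2011), 325--364
\bibitem{FiHa19} T.~Fisher, B.~Hasselblatt, \emph{Hyperbolic flows}, Zurich Lectures in Advanced Mathematics, EMS (2019)
\bibitem{FlFo03} L.~Flaminio, G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003), 465--526
\bibitem{FlFo07} L.~Flaminio, G.~Forni, \emph{On the cohomological equation for nilflows}, J. Mod. Dyn. 1 (2007), 37--60
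\bibitem{Fo08} G.~Forni, \emph{On the Greenfield--Wallach and Katok conjectures in dimension three}, Contemp. Math. 469 (2008), 197--213
\bibitem{GBLe23} Y.~Guedes Bonthonneau, T.~Lefeuvre, \emph{Radial source estimates in H\"older--Zygmund spaces for hyperbolic dynamics}, Ann. H. Lebesgue 6 (2023), 643--686
\bibitem{Gu17} C.~Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. 105 (2017), 177--208
\bibitem{GuKa80} V.~Guillemin, D.~Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980), 301--312
\bibitem{HPPS70} M.~Hirsch, J.~Palis, C.~Pugh, M.~Shub, \emph{Neighborhoods of hyperbolic sets}, Invent. Math. 9 (1970), 121--134
\bibitem{HPS77} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer (1977)
\bibitem{Jo88} J.-L.~Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193
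\bibitem{Ka01} A.~Katok, in collaboration with E.A.~Robinson, Jr., \emph{Cocycles, cohomology and combinatorial constructions in ergodic theory}, Proc. Sympos. Pure Math. 69 (2001), 107--173
\bibitem{KaKo96} A.~Katok, A.~Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996), 191--210
\bibitem{Li72} A.N.~Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Math. USSR-Izv. 6 (1972), 1278--1301
\bibitem{dlL92} R.~de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992), 289--320
\bibitem{LMM86} R.~de la Llave, J.M.~Marco, R.~Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic cohomology equation}, Ann. of Math. 123 (1986), 537--611
\bibitem{Ma77} R.~Ma\~n\'e, \emph{Characterizations of AS diffeomorphisms}, Lecture Notes in Math. 597, Springer (1977), 389--394
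\bibitem{Me21} A.~Meddane, \emph{A Morse complex for Axiom A flows}, arXiv:2107.08875 (2021)
\bibitem{Pa87} J.~Palis, \emph{On the $C^1$ $\Omega$-stability conjecture}, Publ. Math. IH\'ES 66 (1987), 211--215
\bibitem{Pe62} M.M.~Peixoto, \emph{Structural stability on two-dimensional manifolds}, Topology 1 (1962), 101--120
\bibitem{Sh72} M.~Shub, \emph{Structurally stable diffeomorphisms are dense}, Bull. Amer. Math. Soc. 78 (1972), 817--818
\bibitem{Sm67} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967), 747--817
\bibitem{Sm70} S.~Smale, \emph{The $\Omega$-stability theorem}, Proc. Sympos. Pure Math. 14 (1970), 289--297
\bibitem{St58} S.~Sternberg, \emph{On the structure of local homeomorphisms of Euclidean $n$-space, II}, Amer. J. Math. 80 (1958), 623--631
\bibitem{Ve86} W.A.~Veech, \emph{Periodic points and invariant pseudomeasures for toral endomorphisms}, Ergodic Theory Dynam. Systems 6 (1986), 449--473
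\bibitem{Wi13} A.~Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013), 75--165
\end{thebibliography}

\end{document}
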